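\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\d{\partial}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\les{\lesssim}
\def\E{{\mathcal E}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of asymptotic completeness]{Failure of asymptotic completeness for the Einstein--Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

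\begin{abstract}
We construct smooth, asymptotically flat, future geodesically complete solutions to the Einstein--Klein--Gordon equations which do not scatter, and do not settle to a soliton or a black hole. Their ADM mass is arbitrary. The scalar field and the curvature go to zero uniformly, but a prescribed part of the mass, which may be as close to the total as we wish, stays in a ball of radius of order $t^{2/3}$. In this ball, the metric approaches the Einstein--de Sitter metric, and the field decays like $t^{-1}$ instead of $t^{-3/2}$.
\end{abstract}

\maketitle

\section{Introduction}

We consider the large time behavior of the Einstein--Klein--Gordon system in dimension $3+1$:
\begin{equation}\label{eq:EKG}
\begin{aligned}
G[g]&=T[\phi]:=d\phi\otimes d\phi-\frac12\bigl(g^{-1}(d\phi,d\phi)+\phi^2\bigr)g,\\
\square_g\phi&=\phi,
\end{aligned}
\end{equation}
where $g$ is a Lorentzian metric, $G[g]$ is its Einstein tensor, and $\phi$ is real-valued. The data are asymptotically flat, on $\R^3$.

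When the data are small in weighted Sobolev spaces, the development is future complete and the field disperses, essentially like a free wave (P.~LeFloch and Y.~Ma \cite{LM}, Q.~Wang \cite{Wang}, A.~Ionescu and B.~Pausader \cite{IP}). Modified scattering is proved in \cite{IP}; see \cite{MWZ} for recent refinements. Without smallness, a black hole may form. Gravity may also bind the field into a boson star \cite{BW} (for complex $\phi$), or into a long-lived oscillaton \cite{SS}. In spherical symmetry, large generalized solutions are constructed in \cite{LMN}, where their qualitative behavior is left open.

Asymptotic completeness, or soliton resolution (see e.g.\ \cite{Tao}), is the expectation that this list is exhaustive: the final state should consist of black holes, solitons and radiation. We address a very weak form of this statement. Call a future complete solution \emph{dispersive} if $\phi$ and the curvature go to zero uniformly, so that only radiation should remain. A free Klein--Gordon wave of finite energy satisfies
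\begin{equation*}
\lim_{\delta\to0}\ \limsup_{t\to\infty}\ \bigl(\text{energy at time $t$ in the ball of radius }\delta t\bigr)=0,
\end{equation*}
and a long range correction of its phase does not affect this property. Does every dispersive solution of \eqref{eq:EKG} behave in this way? We show that the answer is negative, however small the total mass is.

Our solutions are spherically symmetric. We write them in Gaussian coordinates:
\begin{equation}\label{eq:metric}
g=-dt^2+X^2d\chi^2+R^2g_{{\mathbb S}^2},\qquad x\in\R^3,\quad \chi=|x|.
\end{equation}
The lines $x={\rm Const.}$ are geodesics, and $t$ is their proper time.

\begin{notation}
A dot stands for $\d_t$ at fixed $x$, and a prime for $\d_\chi$. We set
\begin{equation*}
D=X^{-1}\d_\chi,\qquad W=DR,\qquad m=\frac R2\bigl(1+\dot R^2-W^2\bigr).
\end{equation*}
Thus $m$ is the Hawking mass. When $R'>0$, we denote by $\mu(t,r)$ the Hawking mass of the sphere of area radius $r$ at time $t$. We write $f\les g$ if $f\le Cg$, and $f\simeq g$ if $f\les g\les f$. A bound by $t^{\nu+}$ means a bound by $C_\eta t^{\nu+\eta}$ for every $\eta>0$, and $O(t^{-\infty})$ means $O(t^{-k})$ for every $k$.
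\end{notation}

The solutions are parametrized by an asymptotic amplitude $b$. Fix
\begin{equation*}
E(\chi)=0\ \text{ for }\chi\le1,\quad E(\chi)=\tfrac12e^{-1/(\chi-1)}\ \text{ for }\chi>1,\quad W_0=\sqrt{1+2E}.
\end{equation*}

\begin{hyp}\label{hyp}
Let $0<M_0<M$. The function $b\in C_0^\infty(\{|x|<2\})$ is real and radial, and $b=\sqrt{12M_0}$ for $|x|\le1$. The function
\begin{equation*}
m_0(\chi):=\frac14\int_0^\chi s^2\,W_0(s)\,b(s)^2\,ds
\end{equation*}
satisfies $m_0(2)=M$.
\end{hyp}

Such functions $b$ exist for all $0<M_0<M$. Note that $m_0=M_0\chi^3$ for $\chi\le1$.

\begin{theorem}\label{theo:1}
Under Assumption~\ref{hyp}, there exist $t_0>0$, a smooth function $t_\Sigma\le t_0$, and a smooth solution of \eqref{eq:EKG} of the form \eqref{eq:metric} on ${\mathcal M}=\{t\ge t_\Sigma(\chi)\}\subset\R\times\R^3$, such that:
\begin{itemize}
\item $\Sigma=\{t=t_\Sigma(\chi)\}$ is a Cauchy hypersurface. Near infinity, the data on $\Sigma$ differ from those of a static slice of the Schwarzschild solution of mass $M$ (with $\phi=0$) by functions which decay rapidly, with all their derivatives.
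\item $({\mathcal M},g)$ is future causally geodesically complete.
\item For $t\ge t_0$, we have $R'>0$ and, uniformly in $x$,
\begin{equation*}
|\phi|+|\dot\phi|+|D\phi|\les t^{-1},\qquad |{\rm Riem}|\les t^{-2},\qquad |m|/R\les t^{-2/3},
\end{equation*}
where the curvature is measured in orthonormal frames containing $\d_t$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{theo:2}
The solution of Theorem~\ref{theo:1} has the following behavior as $t\to\infty$. Uniformly for $|x|\le1$,
\begin{equation*}
X,\ \frac R\chi=\Bigl(\frac{9M_0}2\Bigr)^{1/3}t^{2/3}\bigl(1+O(t^{-1/3+})\bigr),\qquad
\phi=\sqrt{\frac83}\ \frac{\cos t+O(t^{-1/3+})}{t}\cdot
\end{equation*}
Moreover, for every $\kappa>0$,
\begin{equation*}
\lim_{t\to\infty}\mu\bigl(t,\kappa t^{2/3}\bigr)=\min\Bigl(\frac29\kappa^3,M_0\Bigr),\qquad
\lim_{\delta\to0}\lim_{t\to\infty}\mu(t,\delta t)=M_0.
\end{equation*}
\end{theorem}

The mass $M_0$ is therefore neither bound nor radiated: it forms an expanding piece of the Einstein--de Sitter universe. The remaining mass $M-M_0$ escapes with positive velocity.

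\begin{remark}
The conclusion does not depend on the choice of coordinates. The spheres $\chi=1$ are in free fall, their radius grows like the power $2/3$ of their proper time, and their Hawking mass goes to $M_0$. Since a real field is a particular complex field, the theorems also apply to the model used for boson stars.
\end{remark}

\begin{remark}
We obtain an infinite dimensional family of solutions, but we do not claim that they are stable. Because of the Jeans instability, we expect that they are not. The resolution conjecture for \emph{generic} data remains open.
\end{remark}

To our knowledge, no asymptotically flat solution of \eqref{eq:EKG} with this behavior was known. In the spatially homogeneous case, where the mass is infinite, A.~Rendall \cite{Rendall} proved that a massive field behaves like dust for large time. In spherical symmetry, S.~Gon\c calves and I.~Moss \cite{GM} derived the dust solutions of Tolman and Bondi \cite{Tolman,Bondi} formally, in the limit of a large field mass; our ansatz starts from their computation. For the gravitational Hartree equation, the rate $t^{2/3}$ appears in \cite{KMR} as the distance between two solitons. Sub-ballistic states without solitons were recently constructed by A.~Soffer \cite{Soffer}, for a Schr\"odinger equation with a specially designed nonlinearity; they spread along a sequence of times. A different failure of resolution, for the quintic wave equation, is found in \cite{CHS}.

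The idea of the proof is that large time is a semi-classical limit. On the length scale $t^{2/3}$, dispersion acts at the rate $t^{-4/3}$, which is integrable. This makes it possible to correct a dust solution to all orders, as is done for collapsing stars in \cite{GHJ}. We then solve backward from infinite time, as in \cite{Merle}. The difficulty is that the gravitational potential is of order $t^{-2/3}$, so a direct energy estimate loses a factor $\exp(Ct^{1/3})$, which no expansion in powers of $t$ can compensate.

We avoid this loss by the method of E.~Grenier \cite{Grenier}, in which the phase solves the eikonal equation of the \emph{exact} solution. Here, this amounts to using the Gaussian time of the unknown metric. As observed by T.~Alazard and R.~Carles \cite{AC} for the Schr\"odinger--Poisson system, the gradient of the velocity and the amplitude can then be estimated in the same space, and the attractive sign of the force is harmless. All the linear terms are of order $1/t$, except one, which we remove by a normal form.

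Section~\ref{sec:prelim} gathers the equations and two technical lemmas. In Part~\ref{part:1}, we build an approximate solution. In Part~\ref{part:2}, we turn it into an exact solution, extend the latter to spatial infinity, and prove both theorems.

\section{The equations in Gaussian coordinates, and some estimates}\label{sec:prelim}

For a metric \eqref{eq:metric} and a radial function $\phi$, set
\begin{equation*}
H=\frac{\dot R}R,\quad K=\frac{\dot X}X,\quad \Theta=K+2H,\quad \Pi=\dot\phi,\quad \psi=D\phi.
\end{equation*}
The Klein--Gordon equation reads
\begin{equation}\label{eq:KG}
\dot\phi=\Pi,\qquad \dot\Pi=R^{-2}D(R^2\psi)-\Theta\Pi-\phi,\qquad \dot\psi=D\Pi-K\psi.
\end{equation}
The indices $0,1,2$ refer to $\d_t$, $D$, and a unit vector tangent to the spheres. We have $T_{01}=\Pi\psi$,
\begin{equation*}
T_{00}=\tfrac12(\Pi^2+\psi^2+\phi^2),\qquad T_{11}=\tfrac12(\Pi^2+\psi^2-\phi^2),
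\end{equation*}
and $T_{22}=T_{11}-\psi^2$. The classical formulas for the curvature are
\begin{equation}\label{eq:G}
\begin{aligned}
G_{01}&=-\frac{2\dot W}R, & G_{00}&=-\frac{2DW}R+2KH+\frac{2m}{R^3},\\
G_{11}&=-\frac{2\ddot R}R-\frac{2m}{R^3},\qquad & \Ric_{00}&=-\dot\Theta-K^2-2H^2.
\end{aligned}
\end{equation}
Since $D\dot R=\dot W+KW$, they imply
\begin{gather}
\dot m=\frac{R^2}2\bigl(WG_{01}-\dot RG_{11}\bigr),\qquad Dm=\frac{R^2}2\bigl(WG_{00}-\dot RG_{01}\bigr),\label{eq:m}\\
D(R^3H)=R^2\bigl(W\Theta-\tfrac12RG_{01}\bigr).\label{eq:codazzi}
\end{gather}
Let $\E=G-T$. Then
\begin{equation}\label{eq:ray}
\Ric_{00}-\Pi^2+\tfrac12\phi^2=\tfrac12(\E_{00}+\E_{11}+2\E_{22}),
\end{equation}
and the Bianchi identities are
\begin{align}
\dot\E_{00}+\Theta\E_{00}+K\E_{11}+2H\E_{22}-R^{-2}D(R^2\E_{01})&=(\square_g\phi-\phi)\Pi,\label{eq:B0}\\
\dot\E_{01}+(\Theta+K)\E_{01}-D\E_{11}-\frac{2W}R(\E_{11}-\E_{22})&=(\square_g\phi-\phi)\psi.\label{eq:B1}
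\end{align}
We also write
\begin{equation*}
Y=R/\chi,\qquad Q=X/Y,\qquad J=XY^2=QY^3,\qquad \d_*=\chi^{-1}\d_\chi,
\end{equation*}
so that $\Theta=\d_t\log J$. The operator $\d_*$ preserves smooth radial functions, since $\d_*f(x)=\int_0^1s^2(\Delta f)(sx)\,ds$. The metric is smooth on $\R^3$ if $X$ and $Y$ are smooth, positive, and equal at $x=0$.

In the next two lemmas, the variable is $y\in\R^3$, and $\|\cdot\|_s$ is the norm of $H^s(\R^3)$. A vector field is called radial if it is of the form $f(|y|)y/|y|$.

\begin{lemma}\label{lem:hardy}
The operator ${\mathcal H}f(y)=\int_0^1\sigma^2f(\sigma y)\,d\sigma$ is bounded on $L^\infty$, and on $H^s$ for every integer $s\ge0$. If $\Pi$ and $\Psi$ are radial and $s\ge4$ is an integer, then
\begin{equation*}
\|\Pi\,y\cdot\Psi\|_s\les\|\Pi\|_s\|\Psi\|_{s-1}+\|\Pi\|_{s-1}\|\Psi\|_s.
\end{equation*}
\end{lemma}

\begin{proof}
The first point follows from $\|f(\sigma\,\cdot)\|_{L^2}=\sigma^{-3/2}\|f\|_{L^2}$. If $f$ is radial, so is $|\nabla^kf|$, and Strauss' inequality \cite{Strauss} gives $|y||\nabla^kf|\les\|f\|_{k+1}$. In the Leibniz formula, apply this to the factor which carries at most $s/2$ derivatives.
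\end{proof}

\begin{lemma}\label{lem:P}
Let $D_t=\d_t+V\cdot\nabla$, where $\|\nabla V(t)\|_{W^{k,\infty}}\les t^{-1}$ for every $k$. For $t\ge1$, set
\begin{equation*}
P=(1-t\Delta)^{-1},\qquad Z=-t\dv P.
\end{equation*}
Then $\nabla Z\Xi=(1-P)\Xi$ for every radial vector field $\Xi$. As operators on $H^s$,
\begin{equation*}
\|\nabla P\|\les t^{-1/2},\quad\|Z\|\les t^{1/2},\quad\|[D_t,P]\|\les t^{-1},\quad\|[D_t,Z]\|\les t^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
A radial field is curl free, so $\nabla\dv\Xi=\Delta\Xi$. We have $\|\nabla^kP\|\les t^{-k/2}$ for $k\le2$, and $[D_t,P]=P[D_t,t\Delta]P$, with
\begin{equation*}
[D_t,t\Delta]f=\Delta f-t\,\d_i\bigl((\d_iV_j)\d_jf\bigr)-t(\d_iV_j)\d_i\d_jf.
\end{equation*}
Hence $\|\nabla^k[D_t,P]\|\les t^{-1-k/2}$ for $k\le1$. Finally,
\begin{equation*}
[D_t,Z]=-\dv P-t[V\cdot\nabla,\dv]P-t\dv[D_t,P],
\end{equation*}
and each term is $O(t^{-1/2})$.
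\end{proof}

\part{The approximate solution}\label{part:1}

\section{The dust solution}\label{sec:dust}

Let $t_*(\chi)$ be smooth and nondecreasing, with $t_*=0$ for $\chi\le2$ and $t_*=\chi$ for $\chi\ge3$. Set $\tau=t+t_*(\chi)$. For $\tau>0$, define $R_0$ and $X_0$ by
\begin{equation}\label{eq:dust}
\dot R_0=\Bigl(2E+\frac{2m_0}{R_0}\Bigr)^{1/2},\qquad R_0\big|_{\tau=0}=0,\qquad X_0=\frac{R_0'}{W_0}\cdot
\end{equation}
All the quantities attached to the corresponding metric $g_0$ carry the subscript $0$. This is a Tolman--Bondi metric: its Hawking mass is $m_0$, and $G_{00}=b^2/(2J_0)$ is the only component of its Einstein tensor. It is the Einstein--de Sitter metric for $\chi\le1$, and the Schwarzschild metric of mass $M$ for $\chi\ge2$.

Integrating \eqref{eq:dust}, we find
\begin{equation*}
R_0=m_0^{1/3}\tau^{2/3}F(z),\qquad z=E\,(\tau/m_0)^{2/3},
\end{equation*}
where $F$ is given by
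\begin{equation*}
F^{3/2}h(zF)=1,\qquad h(w)=\int_0^1\Bigl(\frac{s}{2+2ws}\Bigr)^{1/2}ds.
\end{equation*}
For $w\ge0$, we have $(-\d_w)^kh\simeq(1+w)^{-1/2-k}$ and $0\le-w\d_wh/h<1/2$. Using the parametrization $F=h(w)^{-2/3}$, $z=wh(w)^{2/3}$, we infer that $F\in C^\infty([0,\infty))$, $F(0)=(9/2)^{1/3}$, $F\sim\sqrt{2z}$ at infinity, and
\begin{equation*}
F_z\simeq(1+z)^{-1/2},\qquad|\d_z^kF|\les(1+z)^{1/2-k},\qquad\lambda:=zF_z/F\in[0,1/2).
\end{equation*}
Differentiation gives $H_0=2(1+\lambda)/(3\tau)$, and
\begin{equation}\label{eq:Rprime}
\frac{R_0'}{R_0}=\frac{m_0'}{3m_0}(1-2\lambda)+E'\Bigl(\frac\tau{m_0}\Bigr)^{2/3}\frac{F_z}F+t_*'H_0.
\end{equation}
The three terms are nonnegative.

\begin{lemma}\label{lem:dust}
$(1)$ For $t\ge1$ and $\chi\le2$, we have $Y_0\gtrsim t^{2/3}$, $\dot Y_0\gtrsim t^{-1/3}$ and $Q_0\gtrsim1$. If $f$ is one of $\log Y_0$, $\log\dot Y_0$, $Q_0$, $\log Q_0$, then
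\begin{equation}\label{eq:symb}
|(t\d_t)^j\d_x^\gamma f|\les t^{0+}\qquad\text{for all }j,\gamma.
\end{equation}

\noindent$(2)$ For $t\ge1$ and all $x$,
\begin{equation*}
|H_0|+|K_0|+|W_0'/R_0'|\les t^{-1},\qquad H_0>0,\qquad K_0\ge-\frac1{3t},\qquad\dot R_0\les1.
\end{equation*}

\noindent$(3)$ For $\chi\ge2$ and $\tau\ge\chi/4$, we have $R_0\simeq\tau$ and $R_0'\gtrsim1$. If $f$ is $R_0$ or $R_0'$, then $|(\tau\d_t)^j(\chi\d_\chi)^kf|\les f$. The functions $H_0$, $K_0$, $W_0'/R_0'$, and all their derivatives with respect to $(R_0')^{-1}\d_\chi$, are $O(1/\tau)$.
\end{lemma}

\begin{proof}
(1) Here $\tau=t$, and $\chi R_0'/R_0=Q_0W_0=1+x\cdot\nabla\log Y_0$. This quantity equals $1$ for $\chi\le1$. For $1<\chi\le2$, by \eqref{eq:Rprime}, it equals
\begin{equation*}
\frac{\chi m_0'}{3m_0}(1-2\lambda)+\frac{\chi E'}{E}\lambda,\qquad\text{with }\frac{\chi E'}E\ge2.
\end{equation*}
Near $\chi=1$, we have $m_0'\gtrsim1$, and away from $\chi=1$, we have $\lambda\gtrsim1$. Hence $Q_0\gtrsim1$. The other two lower bounds are clear.

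For every $\eta>0$, we have $|\d_\chi^kE|\les E^{1-\eta}$. Therefore $|\d_x^\gamma z|\les(1+z)t^{0+}$, while $t\d_tz=2z/3$. This proves \eqref{eq:symb} for $\log F(z)$ and $\lambda(z)$, and the claim follows.

(2) We have $K_0=H_0+\d_t\log(R_0'/R_0)$. Apply $\tau\d_t$ to \eqref{eq:Rprime}. The last two terms are multiplied by bounded factors. The first one gives $O(m_0'/m_0)$, which is $O(R_0'/R_0)$ by (1). Thus $|K_0|\les1/\tau$. The second term of \eqref{eq:Rprime} shows that
\begin{equation}\label{eq:RE}
R_0'\ge E'm_0^{-1/3}\tau^{4/3}F_z\gtrsim\tau E',
\end{equation}
which bounds $W_0'/R_0'$. Differentiating \eqref{eq:dust} gives $\dot R_0\dot R_0'\ge-m_0R_0'/R_0^2$, so $K_0\ge-m_0/(R_0^2\dot R_0)$. On the other hand, $\dot R_0^2\ge2m_0/R_0$, and so $\tau\le\frac23R_0^{3/2}(2m_0)^{-1/2}$. We conclude that $K_0\ge-1/(3\tau)$.

(3) In this region, $m_0=M$, $E\simeq1$, $E'\simeq\chi^{-2}$ and $z\simeq\tau^{2/3}$. Repeated application of $\tau\d_t$ and $\chi\d_\chi$ multiplies $R_0$, and the last two terms of \eqref{eq:Rprime}, by bounded factors. The only exception is the last term for $2\le\chi\le3$; there, this term and its derivatives are dominated by the second one. We have $R_0'\simeq\tau\chi^{-2}+t_*'\gtrsim1$, and the last assertion follows, using \eqref{eq:RE}.
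\end{proof}

\section{Corrections to all orders}\label{sec:app}

\subsection{Classes of functions}
We consider smooth functions defined for $|x|\le2$ and $t$ large. Let $S^\nu$ be the class of those which satisfy
\begin{equation*}
|\d_t^j\d_x^\gamma f|\les t^{\nu+}\qquad\text{for all }j,\gamma,
\end{equation*}
and let $S^{-\infty}=\bigcap_\nu S^\nu$. Time derivatives gain nothing in $S^\nu$, so factors $e^{\pm it}$ are allowed. We also need
\begin{equation*}
A^\nu=\{f\in S^\nu\ ;\ \dot f\in S^{\nu-1}\},\qquad B^\nu=\{f\in A^\nu\ ;\ \ddot f\in S^{\nu-4/3}\}.
\end{equation*}
In each of the three families, exponents add under multiplication, and the classes are stable under $\d_x$ and, for radial functions, under $\d_*$. Note that $A^\nu\subset B^{\nu+1/3}$. A function in $S^{\nu-1}$ has a primitive in $A^\nu$, with the same support in $x$: integrate from a finite time if $\nu\ge0$, and from infinity if $\nu<0$.

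\begin{proposition}\label{prop:app}
There exist $t_1$, and a smooth spherically symmetric pair $(\bar g,\bar\phi)$ of the form \eqref{eq:metric} on $[t_1,\infty)\times\R^3$, equal to $(g_0,0)$ for $x\notin\supp b$, such that:
\begin{itemize}
\item $\bar\phi=\bar J^{-1/2}\RE(ae^{-it})$, with $a-b\in A^{-1/3}$.
\item $\log(\bar X/X_0)$ and $\log(\bar Y/Y_0)$ belong to $B^{-1/3}$. Moreover, $\bar W-W_0\in\chi^2A^{-1}$ and $\bar m-m_0\in\chi^3S^{-1/3}$.
\item $\square_{\bar g}\bar\phi-\bar\phi$, $\chi^{-1}\bar\E_{01}$, $\bar\E_{00}$, $\bar\E_{11}$ and $\bar\E_{22}$ belong to $S^{-\infty}$.
\end{itemize}
\end{proposition}

We drop the bars during the proof, which takes the next two subsections.

\subsection{The iteration}
The unknowns are a complex amplitude $a$, a correction $\omega$ to $W_0$, and a time delay $\sigma$. They are radial, and supported in $\supp b$. For $\nu\ge1/3$, we say that two such triples are \emph{$\nu$-close} if their difference belongs to
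\begin{equation*}
A^{-\nu}\times A^{-2/3-\nu}\times B^{1-\nu}.
\end{equation*}
A triple is \emph{admissible} if it is $1/3$-close to $(b,0,0)$. With an admissible triple, we associate
\begin{gather*}
Y=Y_0(t+\sigma,x),\quad W=W_0+\chi^2\omega,\quad Q=\frac{1+x\cdot\nabla\log Y}W,\quad X=QY,\\
u=\RE(ae^{-it}),\quad v=\IM(ae^{-it}),\quad\phi=J^{-1/2}u,\quad\Pi=J^{-1/2}\bigl(v-\tfrac12\Theta u\bigr).
\end{gather*}
Thus $W=DR$, and $X=Y$ at the origin. For the moment, $\Pi$ is defined by this formula, and it is used in place of $\dot\phi$ in $T_{11}$. The Klein--Gordon equation is equivalent to $\ddot u+u={\mathcal L}u$, where
\begin{equation*}
{\mathcal L}u=\bigl(\tfrac12\dot\Theta+\tfrac14\Theta^2\bigr)u+J^{-1/2}\dv\bigl(JX^{-2}\nabla(J^{-1/2}u)\bigr).
\end{equation*}
Write $m_0=\chi^3\hat m_0$, and introduce
\begin{equation*}
\Upsilon=\frac{W}{2X^2}J\Pi\,\d_*\phi+uv\,\d_t\Bigl(\frac H{4Q}\Bigr)+\frac H{4Q}\bigl(u{\mathcal L}u+v^2-u^2-2JT_{11}\bigr).
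\end{equation*}
We define successively
\begin{equation}\label{eq:iter}
\begin{aligned}
a^+&=b-i\int_t^\infty e^{it'}{\mathcal L}u\,dt',\qquad\omega^+=\int_t^\infty\frac{\Pi\,\d_*\phi}{2Q}\,dt',\\
\hat m^+&=\hat m_0-\frac H{4Q}uv-\int_t^\infty\Upsilon\,dt',\\
\Gamma&=\Bigl(1+\frac{2W_0\omega^++\chi^2(\omega^+)^2+2(\hat m^+-\hat m_0)/Y}{\dot Y_0(t+\sigma,x)^2}\Bigr)^{1/2}-1.
\end{aligned}
\end{equation}
The equations to be solved are $a=a^+$, $\omega=\omega^+$ and $\dot\sigma=\Gamma$. The term $Huv/(4Q)$ accounts for the pressure $T_{11}$, which is as large as the density, but oscillates.

\begin{lemma}\label{lem:iter}
For an admissible triple,
\begin{equation*}
a^+-b\in A^{-1/3},\quad\omega^+\in A^{-1},\quad\hat m^+-\hat m_0\in S^{-1/3},\quad\Gamma\in S^{-1/3},\quad\dot\Gamma\in S^{-1}.
\end{equation*}
For two $\nu$-close admissible triples, the differences of these quantities belong to the same classes, with all the exponents lowered by $\nu$.
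\end{lemma}

\begin{proof}
Let $f$ satisfy $|(t\d_t)^j\d_x^\gamma f|\les t^{k+}$ for all $j,\gamma$. If $\sigma\in B^{2/3}$, the chain rule shows that $f(t+\sigma,x)\in B^k$. If in addition $\sigma_1-\sigma_2\in B^{1-\nu}$, then
\begin{equation*}
f(t+\sigma_1)-f(t+\sigma_2)=(\sigma_1-\sigma_2)\int_0^1\dot f\bigl(t+\sigma_2+\theta(\sigma_1-\sigma_2)\bigr)d\theta\in B^{k-\nu}.
\end{equation*}
By Lemma~\ref{lem:dust}, we get $\log(Y/Y_0)\in B^{-1/3}$. Hence $Q-Q_0\in B^{-1/3}$, and $Q\gtrsim1$ for large $t$. We obtain
\begin{gather*}
u,v\in S^0,\qquad W,\ Q^{\pm1},\ \log Y,\ \log Q\in B^0,\qquad X^{-1},\ Y^{-1}\in B^{-2/3},\\
\dot Y_0(t+\sigma)^{-2}\in B^{2/3},\qquad Y^{-1}\dot Y_0(t+\sigma)^{-2}\in B^0.
\end{gather*}
For $\nu$-close triples, the differences of all these quantities lie in the same classes, with exponents lowered by $\nu$. The expressions below are polynomials in these quantities and their derivatives, so they inherit this property.

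First, $H,\Theta\in S^{-1}$, and $\dot\Theta,\ \d_t(H/Q)\in S^{-4/3}$. The last term of ${\mathcal L}u$ is the product of $X^{-2}$ by a polynomial in derivatives of $u$, $\log X$ and $\log J$. Therefore ${\mathcal L}u\in S^{-4/3}$. Next, $J^{1/2}\Pi$ and $J^{1/2}\d_*\phi=\d_*u-\frac12u\,\d_*\log J$ belong to $S^0$, and $J^{-1}\in S^{-2}$. Therefore $Q^{-1}\Pi\,\d_*\phi\in S^{-2}$. Finally,
\begin{equation*}
v^2-u^2-2JT_{11}=\Theta uv-\tfrac14\Theta^2u^2-\chi^2X^{-2}(J^{1/2}\d_*\phi)^2\in S^{-1},
\end{equation*}
so $\Upsilon\in S^{-4/3}$. Integration gives the claims on $a^+$ and $\omega^+$, and shows that $\hat m^+-\hat m_0\in A^{-1/3}+S^{-1}$. The fraction in the definition of $\Gamma$ also belongs to $A^{-1/3}+S^{-1}$, and the claims on $\Gamma$ follow.
\end{proof}

Start from $(a_0,\omega_0,\sigma_0)=(b,0,0)$, and set
\begin{equation*}
a_{n+1}=a_n^+,\qquad\omega_{n+1}=\omega_n^+,\qquad\dot\sigma_{n+1}=\Gamma_n.
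\end{equation*}
By Lemma~\ref{lem:iter} and induction, the constant of integration in $\sigma_{n+1}$ can be chosen so that the iterates of order $n$ and $n+1$ are $(n+1)/3$-close. Sum the successive differences, after multiplying the $n$-th one by a cutoff in $t/T_n$ which vanishes for $t\le T_n$. If $T_n\to\infty$ fast enough, Borel's argument yields an admissible triple which is $(n+1)/3$-close to the $n$-th iterate, for every $n$. Using Lemma~\ref{lem:iter} again, we get
\begin{equation}\label{eq:fixed}
a\equiv a^+,\qquad\omega\equiv\omega^+,\qquad\dot\sigma\equiv\Gamma,
\end{equation}
where $\equiv$ denotes equality modulo $S^{-\infty}$.

\subsection{The field equations}
The first relation in \eqref{eq:fixed} gives $\dot u\equiv v$ and $\dot v\equiv-u+{\mathcal L}u$. Hence $\Pi\equiv\dot\phi$ and $\square_g\phi\equiv\phi$. The second relation gives $\chi^{-2}(\dot W+\frac12R\Pi\psi)\equiv0$, that is, $\chi^{-1}\E_{01}\equiv0$. By \eqref{eq:dust}, the third one gives
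\begin{equation*}
\dot Y^2=(1+\dot\sigma)^2\,\dot Y_0(t+\sigma)^2\equiv\frac{W^2-1}{\chi^2}+\frac{2\hat m^+}Y,
\end{equation*}
that is, $\chi^{-3}m\equiv\hat m^+$. The first two points of the proposition are now proved.

Since $\d_t(uv)\equiv v^2-u^2+u{\mathcal L}u$, we find
\begin{equation*}
\chi^{-3}\dot m\equiv\frac W{2X^2}J\Pi\,\d_*\phi-\frac H{2Q}JT_{11}\equiv\frac{R^2}{2\chi^3}\bigl(WT_{01}-\dot RT_{11}\bigr).
\end{equation*}
Comparing with \eqref{eq:m}, we get $\dot Y\E_{11}\equiv0$, hence $\E_{11}\equiv0$. Then \eqref{eq:B1} gives $\E_{22}\equiv0$, and \eqref{eq:B0} gives $\d_t(J\E_{00})\equiv0$.

It remains to check that $J\E_{00}\to0$ as $t\to\infty$. On the one hand, $2JT_{00}-|a|^2\in S^{-1}$, so $JT_{00}\to b^2/2$. On the other hand, by \eqref{eq:m},
\begin{equation*}
\chi^2JWG_{00}=2m'+\chi^2\dot R\,JG_{01}\longrightarrow2m_0'=\tfrac12\chi^2W_0b^2,
\end{equation*}
since $\dot R$ is bounded and $JG_{01}\in S^{-2/3}$. Thus $\E_{00}\equiv0$, and Proposition~\ref{prop:app} is proved.\qed

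\subsection{Bounds in Eulerian variables}
For large $t$, the map
\begin{equation*}
x\mapsto y=\bar Y(t,x)\,x
\end{equation*}
is a diffeomorphism of $\R^3$, and $r:=|y|=\bar R$. The time derivative at fixed $x$ becomes
\begin{equation*}
D_t=\d_t+V\cdot\nabla,\qquad V=\bar H\,y.
\end{equation*}
From now on, $\nabla$ and the Sobolev norms refer to $y$. We set $\bar\Pi=D_t\bar\phi$ and $\bar\Psi=\bar W\nabla\bar\phi$.

\begin{corollary}\label{cor:bounds}
For large $t$, we have $\bar W\simeq1$ and $|V|\les1$, and $\bar\phi$ is supported in $\{r\les t\}$. The following bounds hold in $W^{k,\infty}$, for every $k$:
\begin{align*}
\bar H,\ \bar K,\ \nabla V,\ \nabla\bar W,\ \bar\phi,\ \bar\Pi&=O(t^{-1}),&
\nabla\bar\phi,\ \nabla\bar\Pi&=O(t^{-5/3+}),\\
\dv\bar\Psi,\ \nabla(D_t\bar\Pi+\bar\phi)&=O(t^{-7/3+}),&
D_t\bar W&=O(t^{-2+}).
\end{align*}
\end{corollary}

\begin{proof}
For $\chi\ge2$, this is Lemma~\ref{lem:dust}\,(3). For $\chi\le2$, the matrix
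\begin{equation*}
(\d_xy)^{-1}=\bar Y^{-1}\Bigl(I-\frac{x\otimes\nabla_x\log\bar Y}{\bar Q\bar W}\Bigr)
\end{equation*}
has entries in $S^{-2/3}$. Each derivative in $y$ therefore lowers the exponent of a class $S^\nu$ by $2/3$. The functions $\bar H$, $\bar K$, $\bar\phi$, $\bar\Pi$ and the entries of $\nabla V$ belong to $S^{-1}$. Moreover, $\bar W\in S^0$, and $D_t\bar W,\ D_t\bar\Pi+\bar\phi\in S^{-2}$.

This proves everything, except the $L^\infty$ bounds by $t^{-1}$, where no loss is allowed. For $\bar\phi$ and $\bar\Pi$, they follow from $\bar J\gtrsim t^2$ and $|a|\les1$. For $\bar H$, $\bar K$ and $\nabla\bar W$, they follow from Lemma~\ref{lem:dust}\,(2), since $\bar H-H_0,\ \bar K-K_0\in S^{-4/3}$, $\bar W-W_0\in S^{-1}$ and $\bar R'\simeq R_0'$. Finally, $\nabla V$ is symmetric, with eigenvalues $\bar H$ and $\bar K+D_t\bar W/\bar W$.
\end{proof}

\part{The exact solution}\label{part:2}

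\section{Construction from infinite time}\label{sec:exact}

\begin{proposition}\label{prop:exact}
There exist $t_0$ and a smooth solution of \eqref{eq:EKG} of the form \eqref{eq:metric} on $[t_0,\infty)\times\R^3$, such that
\begin{equation*}
\phi-\bar\phi,\qquad\log(X/\bar X),\qquad\log(R/\bar R),\qquad W-\bar W,
\end{equation*}
and all their derivatives with respect to $D_t$, are $O(t^{-\infty})$ in $H^s(\R^3_y)$, for every $s$.
\end{proposition}

\subsection{Reduced equations}
Write $X=\bar Xe^\xi$, $R=\bar Re^\zeta$ and $\Psi=e^{2\zeta}\psi\,y/r$. Then $D=\bar We^{-\xi}\d_r$. We keep the Klein--Gordon equation \eqref{eq:KG}, the Einstein equations for $G_{01}$ and $\Ric_{00}$, and the identity \eqref{eq:codazzi}. Treating $\Pi$, $\Psi$, $\Theta$ and $W$ as independent unknowns, we are led to
\begin{equation}\label{eq:red}
\left\{
\begin{aligned}
&D_t\phi=\Pi,\\
&D_t\Pi=\alpha\dv\Psi-\phi-\Theta\Pi,\\
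&D_t\Psi=\beta\nabla\Pi+(2H-2\bar H-K)\Psi,\\
&D_t\Theta=-K^2-2H^2-\Pi^2+\tfrac12\phi^2,\\
&D_t\xi=K-\bar K,\qquad D_t\zeta=H-\bar H,\qquad D_tW=-\tfrac12e^{-\zeta}\Pi\,y\cdot\Psi.
\end{aligned}
\right.
\end{equation}
Here $\alpha=\bar We^{-\xi-2\zeta}$, $\beta=\bar We^{2\zeta-\xi}$, $K=\Theta-2H$, and
\begin{equation}\label{eq:H}
H=e^{-3\zeta}\,{\mathcal H}\Bigl[\bar W^{-1}e^{\xi+2\zeta}\bigl(W\Theta-\tfrac12e^{-\zeta}\Pi\,y\cdot\Psi\bigr)\Bigr].
\end{equation}
No derivative of the metric unknowns appears on the right hand side. By Proposition~\ref{prop:app}, \eqref{eq:codazzi} and \eqref{eq:ray}, the approximate solution (for which $\xi=\zeta=0$) satisfies \eqref{eq:red}--\eqref{eq:H} up to errors which are $O(t^{-\infty})$ in every $H^s$. We denote by $\varrho(t)$ any function which is $O(t^{-\infty})$, and we write $\delta\phi=\phi-\bar\phi$, and so on.

The system for the differences is symmetrizable hyperbolic, since $\alpha=e^{-4\zeta}\beta>0$. By Lemma~\ref{lem:hardy}, its lower order terms are smooth maps on the radial subspace of $H^s$, $s\ge4$, and satisfy tame estimates. The standard theory \cite{Majda,Taylor} applies. For each large integer $n$, there is a unique radial solution which equals the approximate solution at $t=n$. The differences belong to every $H^s$, and the solution can be continued backward as long as their $H^4$ norm is bounded. We estimate
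\begin{equation*}
N_s=\|(\delta\phi,\delta\Pi,\delta\Psi,\delta\Theta)\|_s+t^{-1}\|(\xi,\zeta,\delta W)\|_s.
\end{equation*}

\subsection{Uniform bounds}

\begin{lemma}\label{lem:energy}
Let $s\ge4$ be an integer. On any time interval where $N_{s-1}\le C_0t^{-3}$, there is a quantity ${\mathcal N}_s\simeq N_s$ such that
\begin{equation*}
\Bigl|\frac d{dt}{\mathcal N}_s^2\Bigr|\le\frac Ct\,{\mathcal N}_s^2+\varrho(t)\,{\mathcal N}_s.
\end{equation*}
The constants and the function $\varrho$ depend on $s$ and $C_0$, but not on $n$.
\end{lemma}

\begin{proof}
We write ${\mathcal O}$ for any term whose $H^s$ norm is bounded by $Ct^{-1}N_s+\varrho$. By assumption, $\|(\xi,\zeta,\delta W)\|_{s-1}\les t^{-2}$. The tame product estimates then show that terms which are at least quadratic in the undifferentiated differences are ${\mathcal O}$. We use Corollary~\ref{cor:bounds} throughout.

\smallbreak
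\emph{The metric.} Since $r\les t$ on the support of $\bar\phi$, the functions $y\bar\Pi$ and $y\cdot\bar\Psi$ are bounded in $W^{s,\infty}$. By Lemma~\ref{lem:hardy},
\begin{equation*}
\|\delta(e^{-\zeta}\Pi\,y\cdot\Psi)\|_s\les N_s.
\end{equation*}
In the difference of \eqref{eq:H} and its approximate counterpart, the terms linear in $(\xi,\zeta,\delta W)$ have coefficients $O(t^{-1})$. Since ${\mathcal H}$ is bounded, we get
\begin{equation}\label{eq:dH}
\|\delta H\|_s+\|\delta K\|_s\les N_s+\varrho.
\end{equation}
Similarly, $\|\delta H\|_{L^\infty}\les N_{s-1}+\varrho$. Since $\bar H,\bar K,\bar\phi,\bar\Pi$ are $O(t^{-1})$, we infer
\begin{equation}\label{eq:geom}
D_t\delta\Theta={\mathcal O},\qquad D_t\bigl(t^{-1}(\xi,\zeta,\delta W)\bigr)={\mathcal O}.
\end{equation}

\emph{The field.} The terms $\delta(\Theta\Pi)$ and $\delta\bigl((2H-2\bar H-K)\Psi\bigr)$ are ${\mathcal O}$. So is $(\alpha-\bar W)\dv\bar\Psi$, whose norm is bounded by $t^{-4/3+}N_s$. Set
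\begin{equation*}
q=e^{2\zeta-\xi}-1,\qquad\Xi_0=q\nabla\bar\phi,\qquad\Xi_1=q\nabla\bar\Pi.
\end{equation*}
Then $D_t\delta\phi=\delta\Pi$, and
\begin{equation}\label{eq:field}
D_t\delta\Pi=\alpha\dv\delta\Psi-\delta\phi+{\mathcal O},\qquad D_t\delta\Psi=\beta\nabla\delta\Pi+\bar W\Xi_1+{\mathcal O}.
\end{equation}
The term $\bar W\Xi_1$ is too large to be treated as a source, for we only have
\begin{equation}\label{eq:Xi}
\|\Xi_0\|_s+\|\Xi_1\|_s\les t^{-2/3+}N_s.
\end{equation}
However, it oscillates. By \eqref{eq:dH}, $\|D_tq\|_s\les N_s+\varrho$. Using $[D_t,\nabla]=-(\nabla V)\nabla$, we obtain
\begin{equation}\label{eq:osc}
\|D_t\Xi_0-\Xi_1\|_s+\|D_t\Xi_1+\Xi_0\|_s\les t^{-5/3+}N_s+\varrho.
\end{equation}

\emph{The normal form.} We use a version of Alinhac's good unknown \cite{Alinhac}, truncated at the frequency $t^{-1/2}$. With $P$ and $Z$ as in Lemma~\ref{lem:P}, define
\begin{equation*}
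\tilde\phi=\delta\phi+Z\Xi_0,\qquad\tilde\Pi=\delta\Pi+Z\Xi_1,\qquad\tilde\Psi=\delta\Psi-\bar WP\Xi_0.
\end{equation*}
Lemma~\ref{lem:P}, \eqref{eq:Xi} and \eqref{eq:osc} give
\begin{gather*}
D_tZ\Xi_0=Z\Xi_1+{\mathcal O},\qquad D_tZ\Xi_1=-Z\Xi_0+{\mathcal O},\\
D_t(\bar WP\Xi_0)=\bar WP\Xi_1+{\mathcal O},\qquad\alpha\dv(\bar WP\Xi_0)={\mathcal O}.
\end{gather*}
Indeed, each error is bounded by $t^{-7/6+}N_s+\varrho$, or is quadratic. Since $\Xi_1$ is radial,
\begin{equation*}
\bar W\Xi_1-\bar WP\Xi_1=\beta\nabla Z\Xi_1-\bar Wq(1-P)\Xi_1=\beta\nabla Z\Xi_1+{\mathcal O}.
\end{equation*}
Therefore, \eqref{eq:field} becomes
\begin{equation}\label{eq:good}
D_t\tilde\phi=\tilde\Pi+{\mathcal O},\qquad D_t\tilde\Pi=\alpha\dv\tilde\Psi-\tilde\phi+{\mathcal O},\qquad D_t\tilde\Psi=\beta\nabla\tilde\Pi+{\mathcal O}.
\end{equation}

\emph{The energy.} Let
\begin{align*}
{\mathcal N}_s^2={}&\sum_{|\gamma|\le s}\int\bigl(|\d^\gamma\tilde\phi|^2+|\d^\gamma\tilde\Pi|^2+e^{-4\zeta}|\d^\gamma\tilde\Psi|^2\bigr)dy\\
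&+\|\delta\Theta\|_s^2+t^{-2}\|(\xi,\zeta,\delta W)\|_s^2.
\end{align*}
The corrections in $(\tilde\phi,\tilde\Pi,\tilde\Psi)$ are bounded in $H^s$ by $t^{-1/6+}\cdot t^{-1}\|(\xi,\zeta)\|_s$, so ${\mathcal N}_s\simeq N_s$. Apply $\d^\gamma$ to \eqref{eq:geom} and \eqref{eq:good}.

The transport terms contribute $O(t^{-1}N_s^2)$, because $\nabla V=O(t^{-1})$ in $W^{s,\infty}$. The mass terms cancel. The commutators of $\d^\gamma$ with $\alpha\dv$ and $\beta\nabla$ are bounded in $L^2$ by a constant times
\begin{equation*}
\bigl(\|\nabla\bar W\|_{W^{s,\infty}}+\|\nabla(\xi,\zeta)\|_{L^\infty}\bigr)N_s+\|(\xi,\zeta)\|_s\|\nabla(\tilde\Pi,\tilde\Psi)\|_{L^\infty}\les t^{-1}N_s.
\end{equation*}
Since $e^{-4\zeta}\beta=\alpha$, the principal terms add up to
\begin{equation*}
2\int\alpha\dv\bigl(\d^\gamma\tilde\Pi\,\d^\gamma\tilde\Psi\bigr)dy=-2\int\d^\gamma\tilde\Pi\,\nabla\alpha\cdot\d^\gamma\tilde\Psi\,dy.
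\end{equation*}
We conclude by noting that $\nabla\alpha$ and $D_t\zeta$ are $O(t^{-1})$ in $L^\infty$.
\end{proof}

Since $N_s(n)=0$, the Gronwall lemma gives
\begin{equation}\label{eq:gron}
N_s(t)\les\int_t^n\Bigl(\frac{t'}t\Bigr)^C\varrho(t')\,dt'=O(t^{-\infty}),
\end{equation}
uniformly in $n$, provided that the assumption of Lemma~\ref{lem:energy} holds on $[t,n]$. Take $s=4$ and $C_0=1$. If $t_0$ is large enough, independently of $n$, then \eqref{eq:gron} improves the bound $N_4\le t^{-3}$ to $N_4\le t^{-3}/2$ for $t\ge t_0$. By continuity, the solution exists on $[t_0,n]$. By induction on $s$, \eqref{eq:gron} holds on this interval for every $s\ge4$.

\subsection{Passage to the limit, and the constraints}
The equations give uniform bounds for the time derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}$ as $n\to\infty$. The values of ${\mathcal H}f$ on a ball centered at the origin depend only on those of $f$ on this ball. Hence the limit solves \eqref{eq:red}--\eqref{eq:H} on $[t_0,\infty)$, with $N_s=O(t^{-\infty})$ for every $s$. By the equations, the same decay holds after applying powers of $D_t$.

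We now return to the variable $x$. We have $\dot X=KX$, $\dot R=HR$ and $\dot W=-\frac12R\Pi\psi$, and \eqref{eq:H} reads $(R^3H)'=XR^2(W\Theta+\dot W)$. It follows that
\begin{equation*}
\d_t\bigl(X\psi-\phi'\bigr)=0,\qquad\d_t\bigl(R^2(R'-XW)\bigr)=0.
\end{equation*}
Both quantities vanish for the approximate solution, so they go to zero as $t\to\infty$, for fixed $x$. Therefore $\psi=D\phi$ and $W=DR$. At the origin, $W$ is constant and goes to $1$. Thus $X=Y$ there, and $g$ is a smooth metric.

We now know that $\square_g\phi=\phi$, that $\E_{01}=0$ and, by \eqref{eq:ray}, that $\E_{00}+\E_{11}+2\E_{22}=0$. Then \eqref{eq:B1} becomes
\begin{equation*}
D(R^3\E_{11})=-R^2(DR)\,\E_{00}.
\end{equation*}
Since $W>0$, this yields $\|\E_{11}\|_{L^\infty}\le\frac13\|\E_{00}\|_{L^\infty}$. By \eqref{eq:B0},
\begin{equation*}
\|\dot\E_{00}\|_{L^\infty}\le\frac Ct\|\E_{00}\|_{L^\infty}.
\end{equation*}
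On the other hand, $\|\E_{00}\|_{L^\infty}=O(t^{-\infty})$. This follows from \eqref{eq:G} and Proposition~\ref{prop:app}, because $\delta W$ is radial and vanishes at the origin, so that $r^{-2}\delta W$ and $r^{-1}\d_r\delta W$ are uniformly $O(t^{-\infty})$. The Gronwall lemma, used from infinity, gives $\E_{00}=0$. Hence $\E=0$, and Proposition~\ref{prop:exact} is proved.\qed

\section{Spatial infinity: proof of Theorems~\ref{theo:1} and \ref{theo:2}}

The hypersurfaces $t={\rm Const.}$ are asymptotic to cones, because the outer geodesics have a nonzero velocity. To reach a static slice, we extend the solution to negative times when $\chi$ is large.

\begin{lemma}\label{lem:ext}
There exists $\chi_0$ such that the solution of Proposition~\ref{prop:exact} extends to the region $\{\chi\ge\chi_0,\ t\ge-3\chi/5\}$. In this region, $g-g_0$, $\phi$, and all their derivatives, are $O\bigl((|t|+\chi)^{-\infty}\bigr)$.
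\end{lemma}

\begin{proof}
For $t\ge\chi/30$, the estimate follows from Proposition~\ref{prop:exact}. For $\Lambda$ large, consider the trapezoid
\begin{equation*}
-18\Lambda\le t\le\Lambda,\qquad\chi\in I_t:=\bigl\{|\chi-30\Lambda|\le29\Lambda-\tfrac32(\Lambda-t)\bigr\}.
\end{equation*}
It contains the segment $\{\chi=30\Lambda,\ -3\chi/5\le t\le\chi/30\}$. On this trapezoid, $\tau\ge\chi/3$ and $\tau\simeq\chi\simeq\Lambda$. By Lemma~\ref{lem:dust}\,(3), the functions $H_0$, $K_0$, $1/R_0$, $X_0'$ and $W_0'$ are $O(1/\Lambda)$, with all their derivatives. Moreover, $X_0\to1/\sqrt2>2/3$ as $\Lambda\to\infty$, so the sides are spacelike.

We solve backward from $t=\Lambda$ the system made of \eqref{eq:KG} (with $DR$ replaced by $W$), and
\begin{gather*}
\dot X=KX,\qquad\dot R=HR,\qquad\dot W=-\tfrac12R\Pi\psi,\qquad K=\Theta-2H,\\
\dot H=-\tfrac32H^2+\frac{W^2-1}{2R^2}-\tfrac12T_{11},\qquad\dot\Theta=-K^2-2H^2-\Pi^2+\tfrac12\phi^2.
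\end{gather*}
This is a symmetric hyperbolic system in one space dimension. By \eqref{eq:G}, it is satisfied by every solution of \eqref{eq:EKG}, and in particular by $(g_0,0)$. For $s\ge2$, let
\begin{align*}
N^2={}&\|(\phi,\Pi,\psi,H-H_0,\Theta-\Theta_0)\|_{H^s(I_t)}^2\\
&+\Lambda^{-2}\bigl\|\bigl(\log(X/X_0),\log(R/R_0),W-W_0\bigr)\bigr\|_{H^s(I_t)}^2.
\end{align*}
The background field is zero, so the linearized equations for the field and for the metric are decoupled. In this norm, their coefficients are $O(1/\Lambda)$, except for the principal part and the mass term, which are skew-symmetric up to $O(1/\Lambda)$. The boundary terms have the good sign, since the sides are spacelike. As long as $N\le\Lambda^{-2}$, we obtain
\begin{equation*}
-\frac{dN}{dt}\les\Lambda^{-1}N+\Lambda N^2.
\end{equation*}
Since $N=O(\Lambda^{-\infty})$ at $t=\Lambda$, the solution exists on the whole trapezoid for $\Lambda$ large, and $N=O(\Lambda^{-\infty})$ there, for every $s$.

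This solution satisfies \eqref{eq:EKG}. Indeed, the set of times down to which it does is closed. It is also open: by the local existence theorem for \eqref{eq:EKG} (see e.g.\ \cite{Ringstrom}), the data at such a time have a spherically symmetric development, which solves the above system in Gaussian coordinates, and uniqueness applies. Uniqueness also shows that the solutions on the various trapezoids agree with each other, and with the solution of Proposition~\ref{prop:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:1}]
For large $\chi$, the static time $t_S$ of the Schwarzschild metric $g_0$ is given by
\begin{equation*}
dt_S=\Bigl(1-\frac{2M}{R_0}\Bigr)^{-1}\bigl(W_0\,dt+\dot R_0X_0\,d\chi\bigr).
\end{equation*}
As $\chi\to\infty$ with $|t|\le3\chi/5$, the slope of its level curves, $dt/d\chi=-\dot R_0X_0/W_0$, goes to $-1/2$. Moreover, $X_0\ge\dot R_0/W_0\ge(2E/(1+2E))^{1/2}$ for $\chi\ge3$. Increasing $\chi_0$, we may assume that $X>2/3$ in the region of Lemma~\ref{lem:ext}.

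We can then choose a smooth function $t_\Sigma$, with $-0.55\le t_\Sigma'\le0$, which equals $t_0$ for $\chi\le\chi_0$, and whose graph is a level curve of $t_S$ for $\chi\ge\chi_0+1$. The solution is defined on ${\mathcal M}$. Along a causal curve, $|d\chi/dt|\le3/2$ where $\chi\ge\chi_0$. Since $0.55\times3/2<1$, the hypersurface $\Sigma$ is spacelike, and is a Cauchy hypersurface. The description of the data follows from Lemma~\ref{lem:ext}.

The bounds for $\phi$ follow from Corollary~\ref{cor:bounds} and Proposition~\ref{prop:exact}, and $R'=XW>0$. We have $|\bar m|\les\min(\chi^3,1)$ and $\bar R\gtrsim\min(\chi,1)\,t^{2/3}$. With Proposition~\ref{prop:exact} and Lemma~\ref{lem:ext}, this gives $|m|/R\les t^{-2/3}$ and $|m|/R^3\les t^{-2}$. In spherical symmetry, the components of the curvature are linear combinations of $m/R^3$ and of the components of $T$, so they are $O(t^{-2})$.

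Finally, consider a future directed causal geodesic, with affine parameter $\ell$, and let $p=dt/d\ell$. It stays in a compact set as long as $t$ is bounded. By Lemma~\ref{lem:dust}\,(2), we have $H,K\ge-1/(2t)$ for large $t$. The geodesic equation gives
\begin{equation*}
\frac{dp}{d\ell}\le\frac{p^2}{2t}
\end{equation*}
for large $t$, and $|dp/d\ell|\les p^2$ for bounded $t$. Hence the geodesic extends to all values of $t$, with $p\les t^{1/2}$. Therefore $\ell=\int dt/p$ is unbounded, and the geodesic is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:2}]
For $\chi\le1$, we have $X_0=Y_0=(9M_0/2)^{1/3}t^{2/3}$, so $J_0^{-1/2}b=\sqrt{8/3}\,t^{-1}$. The first assertion follows from Propositions~\ref{prop:app} and \ref{prop:exact}.

These propositions also show that $m\to m_0$ and $R/R_0\to1$, locally uniformly in $\chi$. For $\chi\le1$, we have $m_0=\frac29R_0^3t^{-2}$. For fixed $\chi>1$, we have $R_0/t\to\sqrt{2E(\chi)}>0$. Recall that $R$ is increasing in $\chi$. The label of the sphere of radius $\kappa t^{2/3}$ thus converges to the smaller of $1$ and $\kappa(9M_0/2)^{-1/3}$, which gives the first limit. For $0<\delta<1$, the label of the sphere of radius $\delta t$ converges to the solution $\chi_\delta>1$ of $2E(\chi_\delta)=\delta^2$. Hence $\mu(t,\delta t)\to m_0(\chi_\delta)$, and this goes to $m_0(1)=M_0$ as $\delta\to0$.
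\end{proof}

\end{document}
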